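# Oscillatory motions from every initial configuration in the N Body Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Place three bodies with arbitrary positive masses at arbitrary distinct points. We prove that their velocities can be chosen so that the motion has no collisions and is oscillatory:
$$\liminf_{t\to+\infty}\max_{i,j}|q_i-q_j|<\infty,\qquad \limsup_{t\to+\infty}\max_{i,j}|q_i-q_j|=\infty .$$
One can prescribe which body makes each excursion. Bounded, parabolic–elliptic and hyperbolic–elliptic motions also start at every configuration. With the known results on expansive motions, this shows that the initial positions put no restriction on the Chazy class of the final motion. We deduce that every configuration of $N\ge3$ bodies in $\mathbb R^3$, with any masses, starts a motion with oscillating mutual distances.

## 1. Introduction

The motion of $N$ points with masses $m_i>0$ under Newtonian gravitation is governed by
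$$\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{r_{ij}^3},\qquad r_{ij}=|q_i-q_j|. \tag{1}$$
A *configuration* is a list of $N$ distinct positions. We study which behaviors, as $t\to+\infty$, can be reached from a given configuration.

**Final motions:** Let $N=3$. Write $Q_k$ for the vector joining the two bodies other than $k$, and $P_k$ for the vector from their center of mass to body $k$.

**Theorem 1.1** (Chazy [C]). *A solution defined for all $t\ge0$ is of one of the following types.*

- *Expansive: all distances tend to infinity. They all grow linearly ($H$), or all but $|Q_k|$ do ($HP_k$), or all grow like $t^{2/3}$ ($P$).*
- *Hyperbolic–elliptic ($HE_k$) or parabolic–elliptic ($PE_k$): $Q_k$ is bounded, $|P_k|\to\infty$, and $|\dot P_k|$ has a positive or a zero limit, respectively.*
- *Bounded ($B$).*
- *Oscillatory ($OS$): $\max r_{ij}$ is unbounded but does not tend to infinity.*

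Oscillatory motions were the last to be found [Si, A]. Guardia, Martín, Paradela and Seara [GMPS] proved that they exist whenever the three masses are not all equal. Their solutions have very large angular momentum, which forces the triangle to be extremely elongated at all times. It is natural to ask how widespread such motions are.

**Prescribed initial positions:** Maderna and Venturelli showed that parabolic [MV1] and hyperbolic [MV2] motions start at every configuration. Polimeni and Terracini [PoT] extended this to all expansive types. Their solutions minimize the action and have nonnegative energy. This leaves the following problem.

**Question 1.2.** *Given the masses and the initial positions, can one choose the velocities so that the motion is oscillatory? Can one obtain each of Chazy's types?*

### 1.1. Main results

Both answers are positive, with no exceptional masses or configurations.

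**Theorem 1.3.** *Let $m_1,m_2,m_3>0$, let $q^0$ be a configuration, and let $X$ be one of $OS$, $B$, $PE_k$, $HE_k$, $k=1,2,3$. There is a collision-free solution of (1) on $[0,\infty)$, of type $X$, with $q(0)=q^0$. If $q^0$ is not collinear, its energy can be any negative number close enough to zero.*

Together with [MV1, MV2, PoT], this realizes every class of Theorem 1.1 from every configuration. The oscillatory motions can follow any itinerary.

**Theorem 1.4.** *Given the masses and $q^0$, there is $C$ with the following property. For all sequences $k_j\in\{1,2,3\}$ and $R_j>0$, there are a collision-free solution with $q(0)=q^0$ and times $t_1<t_1'<t_2<t_2'<\cdots\to\infty$ such that:*

- *at time $t_j$, $|P_{k_j}|\ge R_j$ and $|Q_{k_j}|\le C$;*
- *at time $t_j'$, all distances are at most $C$.*

The last result concerns any number of bodies.

**Theorem 1.5.** *Let $q^0$ be a configuration of $N\ge3$ bodies in $\mathbb R^3$, with arbitrary masses. Select any nonempty family of disjoint triples of bodies. Assume that $q^0$ is planar, or that no selected triple is collinear. Then there is a collision-free solution on $[0,\infty)$ with $q(0)=q^0$ such that, whenever $i\ne j$ lie in the same selected triple,*
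$$\liminf_{t\to\infty}r_{ij}<\infty,\qquad\limsup_{t\to\infty}r_{ij}=\infty .$$
*All other distances tend to infinity.*

A nonplanar configuration contains a noncollinear triple, so Theorem 1.5 applies to every configuration. Its solutions are oscillatory in the sense of Saari [Sa].

These results have two limitations. For $N\ge4$ it is the triples that oscillate, while the whole system expands. Also, we do not settle Arnol'd's question, recalled in [GMPS], of whether oscillatory motions have positive measure.

### 1.2. Literature

**Oscillatory motions:** The first examples are due to Sitnikov [Si] and Alekseev [A]. Moser [Mos] derived them from homoclinic orbits to infinity, using the invariant manifolds of McGehee [Mc1]. The method was carried to the restricted circular problem in [LS, GMS] and to the full planar problem in [GMPS]; see also [GP]. Paradela and Terracini [PaT] gave a variational construction in a restricted isosceles problem. Gorodetski and Kaloshin [GK] showed that oscillatory motions often have full Hausdorff dimension in two restricted problems. To our knowledge, no earlier construction allows arbitrary initial positions.

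**Dynamics near triple collision:** Triple collision was blown up by McGehee [Mc2]. The spiraling at the Euler configurations was exploited by Devaney [D] and Moeckel [Moe1, Moe2], and later in [MM]. The closest work to ours is [Moe2], which constructs oscillatory motions of small angular momentum for a large but restricted set of masses.

### 1.3. The Moeckel approach

We follow the scheme of [Moe1, Moe2].

1. For small angular momentum, the Lagrange ellipses lie near cycles of restpoints on the triple collision manifold.
2. Some orbits leaving such a cycle pass near an Euler restpoint, where they are wound into a spiral.
3. Spirals meet their mirror images. The resulting connections are concatenated topologically, in the spirit of Easton [E].

For our purpose, the connections must exist and avoid binary collisions for all masses. They must also be accessible from all shapes.

## 2. Outline of the proof

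Fix the energy $h=-1$ and a small angular momentum $c>0$. Modulo rotations, the equilateral Lagrange ellipses give two periodic orbits $\Gamma^\pm$, one for each orientation.

**Step 1: Hyperbolicity** (Theorem 4.1). The orbits $\Gamma^\pm$ are hyperbolic. As $c\to0$, their unstable manifolds approach the manifolds of ejection from triple collision.

**Step 2: Reaching every shape** (Theorem 4.3). A degree argument shows that $W^s(\Gamma^+)\cup W^s(\Gamma^-)$ passes robustly over every shape.

**Step 3: Arbitrarily long excursions** (Theorem 4.4). A shooting argument on a cover of the punctured shape sphere gives a collision-free connection from Lagrange to Euler. From there we follow a collinear orbit to parabolic infinity. This yields heteroclinic orbits between $\Gamma^+$ and $\Gamma^-$ of unbounded size, for one value of $c$. An explicit estimate shows that they miss the binary collisions of the collinear orbit.

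**Step 4: Shadowing.** We concatenate these orbits, allowing errors that decay in time. The errors absorb the influence of additional bodies.

Section 3 sets up coordinates. Section 4 states the results of Steps 1–3, and Section 5 deduces the main theorems. The deferred proofs are in Sections 6–8, and two computations are in the appendices.

## 3. Coordinates for the 3 Body Problem

Until Section 5.3 we consider three bodies in $\mathbb C$, with center of mass at the origin, modulo rotations. Let $U=\sum_{i<j}m_im_j/r_{ij}$. The map $\mathcal R(q,\dot q)=(\bar q,-\dot{\bar q})$ reverses time and preserves $h$ and $c$.

### 3.1. McGehee coordinates

Let $r=(\sum m_i|q_i|^2)^{1/2}$, and let $s$ be the shape of $q$. The shapes form a sphere. Its equator consists of the collinear shapes, and is divided into three arcs by the binary collisions. Write $U(s)$ for the value of $U$ at $r=1$. Put
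$$v=r^{1/2}\dot r,\qquad w=r^{3/2}\dot s,\qquad \omega=c\,r^{-1/2},\qquad d\tau=r^{-3/2}dt .$$
With $J$ a rotation by a right angle, the equations at energy $-1$ are (see [Moe1])
$$\begin{gathered}r'=vr,\qquad \omega'=-\tfrac12v\omega,\qquad v'=\tfrac12(|w|^2+\omega^2)-r,\\ s'=w,\qquad D_\tau w=\nabla U-\tfrac12vw-2\omega Jw,\\ \tfrac12(v^2+|w|^2+\omega^2)+r=U(s).\end{gathered}\tag{2}$$

The collision manifold is $\mathcal C=\{r=\omega=0\}$. Its orbits describe the solutions with $h=c=0$, up to scale. On $\mathcal C$, the function $v$ is nondecreasing and $U(s)\ge v^2/2$.

Each central configuration gives a restpoint with $v>0$, denoted by the same letter. The equilateral shapes $L_\pm$ are nondegenerate minima of $U$. The manifold $W^u_{\rm loc}(L_\pm)$ lies in $\{\omega=0\}$ and is a graph over $(r,s)$. The three Euler shapes are saddles of $U$. Their unstable manifolds have dimension two and are collinear.

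We use the following known facts.

**(F1)** Solutions extend through binary collisions by Levi-Civita regularization, with continuous dependence on the data. At a collision $Q_k=0$, the quantity $\sqrt{Q_k/P_k}$ is smooth in the regularized time and has nonzero derivative.

For a noncollinear solution with $c=0$, this derivative is neither real nor imaginary, since otherwise the regularized state would be collinear. Hence nearby solutions meet both closed arcs of the equator adjacent to the collision. Away from collisions, such a solution crosses the equator transversally.

**(F2)** ([C]; see [MMS].) An orbit of $\mathcal C$ with $v>0$ either converges to a restpoint or is hyperbolic–elliptic. In the second case $v\to\infty$ and the shape tends to a binary collision.

In particular, the two unstable branches in $\mathcal C$ of an Euler restpoint cannot return to the Euler shape, because $U\ge v^2/2$. Each stays in one half of its arc and tends to the collision at that end.

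**(F3)** (Montgomery [Mon1, Mon2].) Let $\Delta$ be the signed area divided by $\sum r_{ij}^2$, normalized so that its extreme values, attained at $L_\pm$, are $\pm1$. If $c=0$, then $\frac d{dt}(f\dot\Delta)=-\tilde f\Delta$ with $f>0$ and $\tilde f\ge0$. If also $h<0$, every solution other than Lagrange's homothetic one meets the equator.

**(F4)** (McGehee [Mc1].) In the regularized collinear problem at fixed negative energy, the parabolic–elliptic orbits form, near infinity, an analytic submanifold.

### 3.2. Coordinates for a distant third body

Choose units with $m_1+m_2=1$. Put $M=1+m_3$, $\mu_1=m_1m_2$, $\mu_2=m_3/M$, and
$$Q=q_2-q_1,\qquad P=q_3-m_1q_1-m_2q_2=\rho e^{i\theta}.$$
Then
$$\ddot Q=-\frac Q{|Q|^3}+\mathcal F,\qquad \mathcal F=m_3\Big(\frac{P-m_1Q}{r_{23}^3}-\frac{P+m_2Q}{r_{13}^3}\Big).$$
Define
$$\ell=\operatorname{Im}(\bar Q\dot Q),\qquad A=\frac Q{|Q|}+i\ell\dot Q,\qquad A_1+ig=e^{-i\theta}A,\qquad W=\operatorname{Re}(e^{-i\theta}\dot Q).$$
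When $c=0$, the vector $z=(g,\ell)$ is a coordinate transverse to the collinear states.

We have $c=\mu_1\ell+\mu_2\rho^2\dot\theta$, $\dot A=i\dot\ell\dot Q+i\ell\mathcal F$ and $\operatorname{Im}(e^{-i\theta}Q)=|Q|(g-W\ell)$. These give the exact equations
$$\dot g=\alpha\ell-\beta W(g-W\ell)-\frac{cA_1}{\mu_2\rho^2},\qquad \dot\ell=-\beta(g-W\ell),\tag{3}$$
where
$$\alpha=\frac{\mu_1A_1}{\mu_2\rho^2}+\operatorname{Re}(e^{-i\theta}\mathcal F),\qquad \beta=m_3|Q|\rho\,(r_{23}^{-3}-r_{13}^{-3}).$$
Since $\beta=O(|Q|^2)$ and $|Q|W^2=O(1)$, the coefficients are continuous through the collisions $Q=0$. Such a collision requires $\ell=0$.

Let $\mathsf a$ be the osculating semimajor axis of $Q$. Its eccentric anomaly $u$ is given by
$$|A|e^{iu}=1-|Q|/\mathsf a+i\operatorname{Re}(\bar Q\dot Q)/\sqrt{\mathsf a}.$$

**Lemma 3.1.** *Consider initial states with $\rho=R$ large, $\dot\rho>0$ small, $z$ and $c$ small, $A_1>0$, and with 1, 2 the closest pair. Follow each orbit while $\dot\rho>0$. It either escapes or reaches the section $S=\{\dot\rho=0\}$ transversally. Moreover:*

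1. *$Q$ stays uniformly bounded, and $z$ varies by at most $CR^{-1/2}(|z(0)|+|c|)$.*
2. *The following depend continuously on the initial state: the final or limiting value $z_*$ of $z$; the final values of $1/\rho$ and $1/u$, set to $0$ for escaping orbits; and the function $\mathcal E$, equal to $\lim\dot\rho$ for escaping orbits and to the final value of $-1/\rho$ otherwise. Here $u$ is a continuous positive lift.*
3. *For fixed $c$, $(g,\ell,\rho,u)$ are coordinates on this part of $S$, and $\mathcal R(g,\ell,\rho,u)=(-g,\ell,\rho,-u)$.*

*Proof.* The energy relation bounds $\mathsf a$ from above, and hence bounds $Q$ and $\ell$. Then $\rho^2\dot\theta$ is bounded, so $\mathsf a$ is also bounded below and $\ddot\rho=-M\rho^{-2}+O(\rho^{-3})$. This gives the alternative. It also shows that, beyond any distance $R'\ge R$, the quantity $\dot\rho^2$ changes by $O(1/R')$ and $\int\rho^{-2}dt=O(R'^{-1/2})$.

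The coefficients of (3) are $O(\rho^{-2})$, so Gronwall's inequality gives item 1. These tail bounds and $\dot u=(|Q|\sqrt{\mathsf a})^{-1}+O(\rho^{-3})\ge C^{-1}$ give item 2.

Finally, $(\mathsf a,g,\ell,u)$ determine the state of the pair relative to the direction of $P$. On $S$, the derivative of the energy in $\mathsf a$ is $\mu_1/(2\mathsf a^2)+O(\rho^{-3})>0$, so the energy determines $\mathsf a$. The formula for $\mathcal R$ follows from the definitions. ∎

An orbit with $\mathcal E=0$ is parabolic–elliptic, and one with $\mathcal E>0$ is hyperbolic–elliptic.

## 4. The Lagrange orbits and their invariant manifolds

**Theorem 4.1.** *For small $c>0$, the orbits $\Gamma^\pm$ are hyperbolic, with two stable and two unstable multipliers. Let $D=W^u_{\rm loc}(L_\pm)\cap\{r_1\le r\le r_2\}$, with $0<r_1<r_2$ small. There are continuous maps $\iota_c:D\to W^u(\Gamma^\pm)$ that converge uniformly to the inclusion as $c\to0$. The backward orbits of their images are collision-free.*

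The proof is in Section 6.

Take sections $\Sigma^\pm$ to $\Gamma^\pm$, exchanged by $\mathcal R$. Give them coordinates $\zeta=(\zeta^s,\zeta^u)\in\mathbb R^2\times\mathbb R^2$ in which $W^s_{\rm loc}=\{\zeta^u=0\}$ and $W^u_{\rm loc}=\{\zeta^s=0\}$. Since $D$ is a ball, $\iota_c(D)$ flows back to $W^u_{\rm loc}\subset\Sigma^\pm$ in a time that is continuous on $D$. By waiting longer we can take these local manifolds as small as we wish.

Let $O\subset\mathbb R^d$ be bounded and open. A continuous map $\overline O\to\mathbb R^d$ is *essential* if it has no zero on $\partial O$ and its Brouwer degree at $0$ is nonzero. A *family* is a continuous family of collision-free orbit segments parameterized by $\overline O$.

**Definition 4.2.**

- A *launch* from a shape $s_0$ is a family, with $d=2$, that ends in $W^s_{\rm loc}$ and for which the initial value of $s-s_0$, in a chart, is essential. A launch from $(r_0,s_0)$ is defined in the same way, with $d=3$.
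- A *crossing* is a pair of families, with $d=4$. The outgoing one runs from $W^u_{\rm loc}$ to $S$, and the incoming one from $S$ to $W^s_{\rm loc}$. The difference of their points on $S$, with $u$ lifted to $\mathbb R$, must be essential.
- An *exit* is a family, with $d=2$, from $W^u_{\rm loc}$ to initial states as in Lemma 3.1, such that $(\mathcal E,\sigma)$ is essential for some continuous $\sigma:\overline O\to\mathbb R$. All nearby orbits with $\mathcal E\ge0$ must be collision-free in the future.

Crossings and exits for the bodies 1 and 2 are defined by relabeling. By excision, $O$ can always be shrunk to a small neighborhood of the zeros.

**Theorem 4.3.** *For every shape $s_0$ without collision and all small $c>0$, there is a launch from $s_0$. If $s_0$ is not collinear and $r_0>0$ is small, there is a launch from $(r_0,s_0)$ for all small $c>0$.*

**Theorem 4.4.** *There is $c_0>0$ such that the following holds for $0<c<c_0$, each sign and each $k$. There is an exit of body $k$ from $\Gamma^\pm$. For every $R$, there is a crossing from $\Gamma^\pm$ to $\Gamma^\mp$ whose points on $S$ satisfy $|P_k|\ge R$ and $|Q_k|\le C$, with $C$ independent of $R$.*

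These theorems are proved in Sections 7 and 8.

## 5. Construction of the oscillatory motions

### 5.1. Chains with decaying errors

Fix a small $c>0$, and let $\mathcal P$ be the return map to $\Sigma^+$ or $\Sigma^-$. We recall the standard boundary value problem near a saddle. In adapted norms there are $\eta>0$ and $\lambda<1$ with the following property. For every $m$ and all $a,b,e_i$ of size at most $\eta$, the problem
$$\zeta_{i+1}=\mathcal P(\zeta_i)+e_i\quad(0\le i<m),\qquad\zeta_0^s=a,\qquad\zeta_m^u=b$$
has a unique small solution. It is continuous in the data and satisfies
$$|\zeta^s_{i+1}|\le\lambda|\zeta^s_i|+|e_i|,\qquad |\zeta^u_i|\le\lambda\big(|\zeta^u_{i+1}|+|e_i|\big).\tag{4}$$
Indeed, summing the stable part forward and the unstable part backward defines a contraction in the supremum norm. We call such a solution a *block of $m$ turns*.

Fix a launch, with domain $O_0$, and crossings with domains $O_1,O_2,\dots$. Each crossing must start at the periodic orbit where the previous object ends. Consider the list
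$$\text{launch},\ n_1\text{ turns},\ \text{crossing }1,\ n_2\text{ turns},\ \dots,\ \text{crossing }J,\ n_{J+1}\text{ turns}.$$
The launch, each turn and each half of a crossing is a *piece*. Number the pieces $i=1,2,\dots$, and assign to each an error $e_i\in\mathbb R^4$.

For $x\in\overline O_0\times\dots\times\overline O_J$, define the pieces as follows.

- In each block, $a$ is the endpoint of the preceding family and $b$ is the initial point of the following one. In the last block, $b=0$.
- An outgoing piece starts at the last point of the preceding block and ends on $S$.
- An incoming piece starts on $S$. It ends at the first point of the next block minus its own error.
- The launch ends in the same way and keeps its original duration.

Let $F_0$ be the initial value of $s-s_0$, or of $(r-r_0,s-s_0)$. For $j\ge1$, let $F_j$ be the endpoint of the $j$-th outgoing piece, plus its error, minus the initial point of the incoming piece. If $F=(F_0,\dots,F_J)$ vanishes, the chain starts at the prescribed data and jumps by exactly $e_i$ after piece $i$.

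**Proposition 5.1.** *There are $\varepsilon_0>0$ and integers $n_j^0$, independent of $J$, such that $F(\cdot,e)$ is essential whenever $n_j\ge n_j^0$ and $|e_i|\le\varepsilon_0i^{-6/5}$.*

*Proof.* By (4), $\zeta^s$ at the end of block $j$ and $\zeta^u$ at the start of block $j+1$ tend to zero as $n_j,n_{j+1}\to\infty$. The same is true of the two errors of crossing $j$, since their indices exceed $n_j$. So $F_j$ is as close as we wish to the essential map of that crossing.

Likewise, $F_0$ is close to the essential map of the launch if $n_1$ is large and $\varepsilon_0$ is small. Thus $F$ is homotopic to the product of these maps, without zeros on the boundary. ∎

### 5.2. Three bodies: Proof of Theorems 1.3 and 1.4

Let $s_0$ be the shape of $q^0$. Take a launch from Theorem 4.3. Take crossings of the bodies $k_j$ from Theorem 4.4, with alternating signs and as large as required.

For $e=0$, a zero of $F$ is a true orbit that makes the first $J$ excursions. Each piece lies in a compact collision-free set independent of $J$. So a subsequence converges, as $J\to\infty$, to an orbit that makes all of them.

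A similarity, with the corresponding change of time, takes its initial configuration to $q^0$. The scale factor lies in a compact range determined by the launch. This proves Theorem 1.4, and hence the case $OS$.

The launch itself contains an orbit that starts at $s_0$ and converges to $\Gamma^\pm$. This is the case $B$.

For $PE_k$ and $HE_k$, use the list consisting of a launch, one long block and an exit. As in Proposition 5.1, the map $(F_0,\mathcal E,\sigma)$ is essential. It therefore takes the values $(0,\delta,0)$ for all small $\delta\ge0$.

Finally, a launch from $(r_0,s_0)$ gives, after rescaling, the energy $-r_0/r(q^0)$. ∎

### 5.3. More bodies: Proof of Theorem 1.5

We treat noncollinear triples in $\mathbb R^3$. The planar case is the same, with the vertical variables omitted.

Call *groups* the selected triples and the remaining single bodies. Choose a vector for each group, and let $w_a$ be the vector of the group of body $a$. For a generic choice there is $\kappa>0$ such that
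$$|q_a^0-q_b^0+t(w_a-w_b)|\ge3\kappa(1+t),\qquad t\ge0,$$
whenever $a,b$ lie in different groups. We give the center of mass of each group the velocity $Vw_a$, with $V$ large.

For each triple, fix a launch and a sequence of crossings in which every body makes arbitrarily long excursions. Shrink the launch so that, for small errors, its initial shapes are realized continuously by positions within $\kappa/2$ of the given ones.

*Transverse variables.* Consider the relative state of a triple, rescaled to energy $-1$, modulo $SO(3)$. Where the angular momentum is nonzero, these states form a manifold. The planar level $c$ is an invariant submanifold of codimension three.

Extend each section off this submanifold, with a transverse coordinate $\nu\in\mathbb R^3$. On $\Sigma^\pm$ and $S$, use the deviation of the angular momentum from $c$ and two coordinates that vanish on planar states. At the start of the launch, let $\nu$ be the angular velocity of a rigid rotation added to the velocities. This keeps the positions fixed, and it is transverse because the triangle is not collinear and $c^2\ne2r^2$.

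Let $\mathcal P_i$ be the unperturbed map of piece $i$, and $T_i$ its linearization in $\nu$. Suppose that the differences between the external accelerations of the three bodies have time integral at most $\phi$ over the piece. If $K_i(|\nu|+\phi)\le1$, the true endpoint satisfies
$$|\zeta^+-\mathcal P_i(\zeta)|\le K_i(|\nu|+\phi),\qquad|\nu^+-T_i\nu|\le K_i(|\nu|^2+\phi),\tag{5}$$
and the energy changes by at most $K_i\phi$. Enlarge $K_i$ so that it also bounds the diameter of the triple during the piece, that diameter times the duration, and all norms $\|T_l^{-1}\cdots T_i^{-1}\|$ with $l\le i$.

Along a Lagrange ellipse of side $\mathsf d(t)$ and total mass $M$, vertical variations solve $\ddot\xi=-M\xi/\mathsf d^3$. The two Cartesian coordinates of the Kepler ellipse solve this equation, so all its solutions are periodic. Hence $T_i=I+O(|\zeta|)$ for a turn starting at $\zeta$.

By (4), the sum of $|\zeta|$ over a block is bounded independently of its length. So the constants of all pieces before crossing $j+1$ have a bound that does not depend on the lengths of the blocks. Increasing the $n_j$, we can assume
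$$K_i\le K\,i^{1/10}.$$

*The fixed point problem.* For each triple take unknowns $x,e,f$ with
$$|e_i|\le\varepsilon_0i^{-6/5},\qquad|f_i|\le\varepsilon i^{-5/2}.\tag{6}$$
Define the pieces as in Section 5.1. Define $\nu_i$ backward from the final value $0$, by $\nu_{i+1}=T_i\nu_i+f_i$. Then $|\nu_i|\le C\varepsilon i^{-7/5}$.

Now integrate (1) from the launches. Whenever a triple ends a piece, reset its reduced state to the initial state of its next piece, including the assigned value of $\nu$. Keep its energy, the motion of its center of mass, and the frame determined by its angular momentum and a Jacobi vector. When it ends its list, freeze its relative positions. Let $\Phi(x,e,f)$ be the list of the observed errors $\zeta^+-\mathcal P_i(\zeta)$ and $\nu^+-T_i\nu$.

Suppose that, up to some time, the energies of the triples stay within a factor two of their initial values, and bodies of different groups are at distance at least $\kappa(1+Vt)$. Then piece $i$ starts after time $(i-1)/C$, and
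$$\phi_i\le CK_iV^{-1}i^{-3}.$$
The energies and the velocities of the centers of mass therefore change by $O(1/V)$. Each body stays within $\kappa/2+Ct$ of $q_a^0+Vtw_a$. So both assumptions persist for large $V$.

By (5), the two observed errors of piece $i$ are at most
$$C(\varepsilon+V^{-1})\,i^{-13/10}\qquad\text{and}\qquad C(\varepsilon^2+V^{-1})\,i^{-27/10}.$$
Choose $\varepsilon$ small and then $V$ large, independently of $J$. Then $\Phi$ is well defined and continuous, with values in the interior of the box (6).

Deforming $\Phi$ to zero and using Proposition 5.1, we see that the system $F(x,e)=0$, $(e,f)=\Phi(x,e,f)$ has nonzero degree. At a solution every reset is trivial. We obtain a true solution of (1), valid until the first triple ends its list. That time tends to infinity with $J$, and a convergent subsequence gives the theorem. ∎

## 6. Uniform hyperbolicity: Proof of Theorem 4.1

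The hyperbolicity of very eccentric Lagrange orbits is known [HO]. We need a version that is uniform as $c\to0$.

### 6.1. A skew product

Let $y=(s,w)$ be local coordinates centered at $(L_\pm,0)$. Put $\varrho=\sqrt{2r}$ and $b=(v,\omega,\varrho)$. The energy relation is $|b|^2=2U(s)-|w|^2$, and $\omega\varrho=\sqrt2\,c$.

The set $y=0$ is an invariant sphere, carrying a vector field $Y$. Let $\Gamma_0$ be its subset $\{\omega\varrho=0,\ \omega,\varrho\ge0\}$. This is a cycle formed by two restpoints, the homothetic orbit $\omega=0$ and the Lagrange parabola $\varrho=0$. The orbits $\Gamma^\pm$ converge to it as $c\to0$.

The field
$$v\partial_v+(\omega^2-\varrho^2)(\omega\partial_\omega-\varrho\partial_\varrho)$$
preserves $\omega\varrho$ and is transverse to the spheres near $\Gamma_0$. Project $b$ along it to a point $\hat b$ of the invariant sphere. Then $(\hat b,y)$ are coordinates.

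For fixed $y$, the field $\hat b'$ annihilates $\omega\varrho$. The only critical points of this function near $\Gamma_0$ are two nondegenerate saddles. Hence $\hat b'$ is a smooth multiple of $Y$, with factor $1$ at $y=0$. After a change of time,
$$\hat b'=Y(\hat b),\qquad y'=\mathcal A(\hat b)y+O(|y|^2).$$
The linear part is
$$s''+\tfrac12vs'+2\omega Js'=Hs,\qquad H=D^2U(L_\pm)>0.\tag{7}$$

We show below that (7) has no nonzero bounded solution over $\Gamma_0$. Since $\Gamma_0$ is chain recurrent, the theorem of Sacker–Sell and Selgrade [SS, Se] then gives an exponential dichotomy over $\Gamma_0$. It extends to the nearby periodic orbits. The dimensions are $2+2$, as at the restpoints.

The fiberwise local unstable manifolds are graphs of uniform size that depend continuously on $\hat b$. Over the homothetic orbit they make up $W^u_{\rm loc}(L_\pm)\cap\{r>0\}$. Moving $\hat b$ to a nearby point of $\Gamma^\pm$, and keeping the graph coordinate, defines $\iota_c$.

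### 6.2. Absence of bounded solutions

At a restpoint the exponents solve $\Lambda^2+\frac12v\Lambda=\mathsf h$, with $\mathsf h>0$ an eigenvalue of $H$. They are real and of opposite signs. So a bounded solution along a connection decays at both ends, with exponential rate greater than $|v|/2$.

If $\omega=0$, diagonalize $H$. A nonzero decaying component would have a positive maximum or a negative minimum, which (7) forbids.

Write the Lagrange parabola as $q=X(t)q^*$, where $q^*$ has unit sides and $\ddot X=-MX/|X|^3$, with $M$ the total mass. A bounded solution of (7) gives a Jacobi field $\xi(t)n$, where $n\ne0$ is a centered vector Hermitian orthogonal to $q^*$. The decay rate gives $\xi=O(|t|^{1/3})$ and $\dot\xi=O(|t|^{-2/3})$. The second variation of the action on this field thus converges, and it vanishes by integration by parts.

Following Venturelli [V], write the Lagrangian as
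$$\sum_{i<j}\frac{m_im_j}M\Big(\frac12|\dot q_i-\dot q_j|^2+\frac M{r_{ij}}\Big).$$
The second variation is then a positive combination of the numbers $\mathcal Q(\kappa_{ij}\xi)$. Here $\kappa_{ij}=(n_i-n_j)/(q_i^*-q_j^*)$, and $\mathcal Q$ is the second variation of the Kepler action along $X$.

In the variable $\sqrt X$, the zero-energy Jacobi metric is Euclidean and the parabola is a line. So $\mathcal Q\ge0$ on compactly supported fields. A cutoff extends this to fields with the above growth. Hence each $\mathcal Q(\kappa_{ij}\xi)$ vanishes, and each $\kappa_{ij}\xi$ solves the Kepler Jacobi equation
$$\ddot\chi=\frac M{2|X|^3}\chi+\frac{3MX^2}{2|X|^5}\bar\chi .$$

If $\xi\not\equiv0$, this forces all $\kappa_{ij}$ onto one real line through $0$. The cyclic identity $\sum\kappa_{ij}(q^*_i-q^*_j)=0$ then makes them equal. So $n$ is a multiple of $q^*$, a contradiction. ∎

## 7. Reaching every shape: Proof of Theorem 4.3

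By Theorem 4.1 and the symmetry $\mathcal R$, it suffices to find essential families with $c=0$ that start in $W^u_{\rm loc}(L_\pm)\cap\{r>0\}$ and end at the given shape. We may assume $\Delta(s_0)\ge0$.

Take a disc in $W^u_{\rm loc}(L_+)\cap\{r=r_1\}$ lying over a small disc of shapes centered at $L_+$. On the orbits through its boundary, $\Delta\to1$ in the past. By (F3), $\dot\Delta<0$ until they meet the equator, and they do meet it. By (F1), the first meeting depends continuously on the orbit.

Attach these orbit segments to the disc. We obtain a map from a larger disc to the closed hemisphere. The attached collar avoids $L_+$, so the boundary winds once around the equator. The degree over each noncollinear $s_0$ is therefore $\pm1$.

If $s_0$ is collinear, prolong slightly those segments that end near $s_0$. This pushes the boundary into the other hemisphere near $s_0$, and the degree is again $\pm1$. In both cases the preimages of $s_0$ are reached before any collision. A small neighborhood of them is the required family.

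To prescribe $r_0$, let $\Delta(s_0)>0$. Make the same construction in $\mathcal C$, with a disc small enough that $\Delta>\Delta(s_0)/2$ on it, and stop the orbits when $\Delta=\Delta(s_0)/2$. This happens in finite time by (F2).

Now let the initial value of $r$ vary in a small interval $[0,r_2]$, keeping the same $\tau$-durations. The final size vanishes at one end of this interval and is bounded below at the other. So the final value of $(r,s)$ has degree $\pm1$ over $(r_0,s_0)$, for all small $r_0>0$. ∎

## 8. From triple collision to infinity: Proof of Theorem 4.4

Relabel so that $k=3$ and $m_2\le m_1$, and use the units of Section 3.2. Let $L$ be either of $L_\pm$. Let $E$ be the Euler restpoint with body 2 in the middle.

**Lemma 8.1.** *The two exponents of $E$ transverse to the collinear states are nonreal, with negative real part.*

This is proved in Appendix A. Denote these exponents by $\Lambda$ and $\bar\Lambda$.

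### 8.1. A collision-free connection from Lagrange to Euler

Near $E$ in $\{\omega=0\}$, choose analytic coordinates $(\xi^s,\xi^u)$ that straighten the local stable and unstable manifolds, with $\xi^u=(r,\xi_1)$. We allow $r<0$ in (2). Fix a small box in which, for adapted norms, $|\xi^s|$ decreases and $|\xi^u|$ increases exponentially.

Parameterize the orbits of $W^u(L)\cap\mathcal C$ by an angle $\vartheta$ on a small circle of shapes around $L$.

**Lemma 8.2.** *For some $\vartheta_0$, the orbit converges to $E$ without collisions, and its coordinate $\xi_1(\vartheta)$ in the box has an isolated zero with a change of sign at $\vartheta_0$.*

*Proof.* On these orbits $U\ge v^2/2>U(L)$. So their shapes stay in the annulus obtained by removing $L_\pm$ from the sphere. Lift them to its universal cover, so that $\vartheta\in\mathbb R$. The equator lifts to a line. Fix a lift $I$ of the open arc containing $E$. Its complement in the line consists of two closed rays.

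Call $\vartheta$ *left* or *right* according to which ray its orbit meets first. If it meets neither, (F2) shows that the shape converges to a point of the line. We then call $\vartheta$ left, right or *central*, according to the position of that point. Central orbits converge to $E$ without collisions. Deck translations show that both left and right parameters exist.

We claim that the left parameters form an open set. There are three cases.

- If the orbit meets the left ray, openness follows from (F1), even when the meeting is a collision at the endpoint of $I$.
- If the shape converges to a collision, then $v\to\infty$. The inequality $U\ge v^2/2$ traps nearby orbits close to that collision.
- If the orbit converges to an Euler restpoint on the left ray, nearby orbits converge to it or follow one of its unstable branches. By (F2) and the same trapping, they remain close to a closed arc of the left ray. They are neither right nor central.

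The right parameters form an open set for the same reasons.

Near a central parameter, the central ones are the zeros of the analytic function $\xi_1(\vartheta)$. The central set is closed and is not all of $\mathbb R$, so it is discrete. Each complementary interval is entirely left or entirely right. Hence some central $\vartheta_0$ separates intervals of different kinds.

Near $\vartheta_0$, the sign of $\xi_1$ determines which unstable branch of $E$ the orbit follows, and therefore its kind. So $\xi_1$ changes sign. ∎

### 8.2. A collinear orbit from Euler to parabolic infinity

For collinear motion put $x=Q\ge0$. Then $r_{23}=\rho-m_1x$, $r_{13}=\rho+m_2x$, and by convexity
$$\ddot\rho=-M\big(m_1r_{13}^{-2}+m_2r_{23}^{-2}\big)\le-M\rho^{-2}.$$
Call an orbit of $W^u(E)\cap\{r>0\}$ *free* if body 3 never collides after the ejection, which we place at $t=0$. On a free orbit $\rho$ is positive and concave, hence increasing. The quantity $\dot\rho^2/2-M/\rho$ is nonincreasing, with nonnegative limit. Therefore
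$$\dot\rho^2\ge2M/\rho,\qquad\rho^3\ge\tfrac92Mt^2.\tag{8}$$
Negative energy forces $x$ or $r_{23}$ to stay bounded for large $t$. The second possibility would cause a collision of 2 and 3. So $x$ is bounded.

Parameterize these orbits by $p$ in an interval. Let its left end correspond to the branch in $\mathcal C$ that tends to the collision of 1 and 2.

**Lemma 8.3.** *After a translation of $p$, the orbit $p=0$ is free and parabolic–elliptic. The orbits with small $p<0$ are free and hyperbolic–elliptic. There are arbitrarily small $p>0$ whose orbits are not free.*

*Proof.* Let $\kappa_E$ be the value of $x/\rho$ at $E$. Choose $C$ so that $\ddot\rho\ge-C/(2\rho^2)$ when $x\le\kappa_E\rho$, and so that nonpositive energy implies $\dot\rho^2\le C/\rho$ when $x=\kappa_E\rho$. In the open, scale-invariant region
$$x<\kappa_E\rho,\qquad\dot\rho>\sqrt{C/\rho},$$
the quantity $\dot\rho^2-C/\rho$ is nondecreasing. So the region is forward invariant, and its orbits escape hyperbolically. Conversely, every $HE_3$ orbit enters it.

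The free hyperbolic–elliptic orbits thus form an open set. By (F2), it contains all parameters near the left end.

The homothetic orbit is not free. Let $p=0$ be the infimum of the parameters that are not free. Its orbit has $\dot\rho\ge0$, so it has no triple collision. It has no collision of 2 and 3, since such a collision persists in the collinear problem. So it is free. By openness it is not hyperbolic–elliptic, and hence it is parabolic–elliptic.

The parabolic parameters $p\le0$ form a closed set, which is locally analytic by (F4). It omits a neighborhood of the left end, so it is discrete. ∎

Call this orbit $\gamma$, and let $t_1$ be the time of its first binary collision. Along $\gamma$, system (3) with $c=0$ is the transverse variational equation. Its coefficients are integrable at infinity.

**Lemma 8.4.** *The solution of this equation with $z(\infty)=(0,1)$ has $\ell>0$ on $[t_1,\infty]$.*

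This estimate, proved in Appendix B, is what excludes collisions.

### 8.3. The passage near the Euler restpoint

Let $y\in\mathbb C$ be a coordinate transverse to the collinear states near $E$. These states are invariant, so $y'=\mathcal By$ for a smooth real matrix function $\mathcal B$. Choose $y$ so that $\mathcal B(E)$ is multiplication by $\Lambda$.

Fix a point of $\gamma$ inside the box as the origin of $\tau$. For each $y_0\in\mathbb C$, exactly one transverse variation along $\gamma$ is asymptotic to $y_0e^{\Lambda\tau}$ as $\tau\to-\infty$. Its limit $z(\infty)=\Psi y_0$ defines a real linear isomorphism $\Psi$. Fix $y_0$ with $\Psi y_0=(0,1)$, and put
$$\mathcal S(\sigma)=\Psi(y_0e^{\Lambda\sigma}).$$

Use flow box coordinates $(p,\sigma)$ on $W^u_{\rm loc}(E)$. Here $p$ labels the orbit, and $\sigma$ is the $\tau$-time remaining until a transversal through the chosen point.

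**Lemma 8.5.** *For all small $\sigma_0,\delta>0$ there are $p_-<0<p_+$, a number $\epsilon>0$, a bounded open set $\Omega\subset\mathbb R^2$, and continuous maps*
$$\iota:\overline\Omega\to W^u_{\rm loc}(L)\cap\{r>0\},\qquad(p,\sigma):\overline\Omega\to[p_-,p_+]\times[-\sigma_0,\sigma_0].$$
*The second map takes boundary to boundary and has degree $\pm1$. Every orbit starting close enough to $\iota(x)$, with any sufficiently small $c$, reaches the situation of Lemma 3.1 and satisfies:*

1. *it has no collision before reaching $S$, and none at all if it escapes;*
2. *$\mathcal E>0$ if $p(x)=p_-$, and $\mathcal E<0$ if $p(x)=p_+$;*
3. *$|z_*/\epsilon-\mathcal S(\sigma(x))|<\delta$.*

*Proof.* Consider the points of $W^u_{\rm loc}(L)$ with $(\vartheta,r)$ in a small rectangle around $(\vartheta_0,0)$. Flow them into the box for a fixed time. The sign of $r$ is preserved. By Lemma 8.2, $\xi^u$ has a single zero on this rectangle, of degree $\pm1$.

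Flow for a further time $T$, stopping each orbit when it reaches the boundary of the box. This deforms $\xi^u$ without creating zeros. For large $T$, all orbits from the boundary of the rectangle have stopped. Hence $\xi^u(T)$ has degree $\pm1$ over the interior of the unstable disc. Let $\Omega$ be the preimage of the open flow box $(p_-,p_+)\times(-\sigma_0,\sigma_0)$. This defines $\iota$ and $(p,\sigma)$.

For $0\le\tau\le T$, these orbits lie within $C(e^{-a\tau}+e^{-a(T-\tau)})$ of $E$, for some $a>0$. Since multiplication by $e^{\Lambda\tau}$ is conformal, $\tilde y=e^{-\Lambda\tau}y$ satisfies
$$|\tilde y'|\le C\big(e^{-a\tau}+e^{-a(T-\tau)}\big)|\tilde y| .\tag{9}$$
As $T\to\infty$, the set $\Omega$ shrinks to $(\vartheta_0,0)$, whose orbit is not collinear. By (9), $\tilde y(T/2)$ converges uniformly to some $y_\infty\ne0$.

Since $\Lambda$ is not real, there are arbitrarily large $T$ with $e^{\Lambda T}y_\infty=\epsilon y_0$ and $\epsilon>0$. Along these values, (9) shows that $y(T+\tau)/\epsilon$ converges to the transverse variation asymptotic to $y_0e^{\Lambda\tau}$ along the collinear orbit through $(p,\sigma)$. By (3) and (F1), this convergence extends to $z/\epsilon$ on any subsequent bounded time interval. For $p=0$, the limit tends to $\mathcal S(\sigma)$ at infinity.

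We now fix the constants in order.

1. Take $\sigma_0$ so small that, for $p=0$ and $|\sigma|\le\sigma_0$, the limiting $\ell$ has a positive lower bound from slightly before $t_1$ onward. Lemma 8.4 allows this.
2. Take $R$ so large that the variation in Lemma 3.1(1) is small compared with $\delta$ and with that bound.
3. Take $p_\pm$ from Lemma 8.3, so small that the orbits and their variations stay close to those with $p=0$ until $\rho=R$. The orbit $p_+$ is not free, so it has $\mathcal E<0$.
4. Take $T$ large.
5. Take $c$ and the perturbation of the initial point small, depending on $\epsilon$.

Items 2 and 3 follow. Until shortly before $t_1$, the orbit is near a collision-free path. Afterward $\ell>0$ and body 3 stays away from the pair. This gives item 1. ∎

### 8.4. Matching at the apocenter

Write $\widehat z=(-g,\ell)$ for $z=(g,\ell)$. Use polar coordinates in the $z$-plane, with the angle $\psi$ measured from $(0,1)$.

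Since $\mathcal S$ is a linear image of a logarithmic spiral, it is an analytic graph $\log|z|=\varphi(\psi)$, $\psi\in\mathbb R$. The difference $\varphi(\psi+\pi)-\varphi(\psi)$ is a nonzero constant, so $\varphi$ is not even. Thus $\varphi(\psi)-\varphi(-\psi)$ has an isolated zero of odd order at $0$. It follows that
$$\mathcal S(\sigma)-\widehat{\mathcal S}(\sigma')$$
has an isolated zero of index $\pm1$ at the origin.

Choose $\sigma_0$ so that this is its only zero in $[-\sigma_0,\sigma_0]^2$. Choose $2\delta$ smaller than its minimum norm on the boundary. Apply Lemma 8.5, and fix $c$ so small that the lemma applies to the points $\iota_c(\iota(x))\in W^u(\Gamma^\pm)$.

The map $(\mathcal E,\sigma)$ on $\overline\Omega$ is homotopic to $(-p,\sigma)$ without boundary zeros. This gives the exit.

Let $a(x)$ and $b(x)$ be the final values of $1/\rho$ and $1/u$. They are continuous, nonnegative, and have the same zeros. Primes will denote values at $x'$. On $\overline\Omega\times\overline\Omega$ define
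$$G_n=\Big(\frac{z_*-\widehat z_*'}\epsilon,\ \ a-a',\ \ \frac{bb'}{b+b'}-\frac1{2\pi n}\Big),$$
where the fraction $bb'/(b+b')$ is $0$ if $b=b'=0$.

Deform $z_*/\epsilon$ linearly to $\mathcal S(\sigma)$, and deform both $a$ and $b$ linearly to $\max(p,0)$. Throughout, $a$ and $b$ have the same zeros. For large $n$ no zero of $G_n$ appears on the boundary. By symmetry it suffices to check $x\in\partial\Omega$.

- If $|\sigma|=\sigma_0$, the first component is nonzero.
- If $p=p_-$, then $b=0$ and the last component is negative.
- If $p=p_+$ and $a=a'$, compactness bounds $b$ and $b'$ from below. So the last component is positive for large $n$.

At the end of the deformation, $G_n$ is a function of $(p,\sigma,p',\sigma')$. It has one zero, at $\sigma=\sigma'=0$ and $p=p'=1/(\pi n)$, of index $\pm1$. Since $(p,\sigma)$ has degree $\pm1$, the map $G_n$ is essential.

At a zero of $G_n$ both orbits reach $S$. Restrict to a small neighborhood $O$ of the zeros. There the components of $G_n$ are nonvanishing multiples, of constant sign, of
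$$g+g',\qquad\ell-\ell',\qquad\rho-\rho',\qquad u+u'-2\pi n .$$
By Lemma 3.1(3), this is the difference between the endpoint of the first orbit and the $\mathcal R$-image of the endpoint of the second. That image lies in $W^s(\Gamma^\mp)$. We have constructed a crossing.

Finally, at a zero one of $b,b'$ is at most $1/(\pi n)$. Hence $a=a'\to0$ as $n\to\infty$, with $c$ fixed. So the crossings are arbitrarily large. ∎

## Appendix A. Proof of Lemma 8.1

Scale the Euler configuration so that $r_{12}=a$, $r_{23}=b$ and $a+b=1$. Consider the operator $\xi\mapsto\big(\sum_jm_j(\xi_i-\xi_j)/r_{ij}^3\big)_i$. Besides the constants, its eigenvectors are the centered configuration and $(b/m_1,-1/m_2,a/m_3)$. The corresponding eigenvalues are
$$\lambda_1=m_1+m_3+m_2(a^{-2}+b^{-2}),\qquad\lambda_2=\frac{m_1+m_2b}{a^3}+\frac{m_3+m_2a}{b^3}.$$
The transverse exponents solve $\Lambda^2+\frac v2\Lambda+\frac{v^2}2(\lambda_2/\lambda_1-1)=0$. So we must show $\lambda_2-\lambda_1>\lambda_1/8$. We have
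$$\lambda_2-\lambda_1=m_1(a^{-3}-1)+m_3(b^{-3}-1)+m_2(b-a)(a^{-3}-b^{-3}),$$
and all three terms are nonnegative. The central configuration equations for $q_2-q_1$ and $q_3-q_2$ give $\lambda_1\le(m_1+m_2)a^{-3}$ and $\lambda_1\le(m_2+m_3)b^{-3}$.

If $a\le1/2$, then $\lambda_2-\lambda_1\ge\frac78m_1a^{-3}\ge\frac7{16}\lambda_1$, because $m_1\ge m_2$.

If $b\le1/2$, then
$$b^3(\lambda_2-\lambda_1)\ge\tfrac78m_3+m_2\Big[\big((b/a)^3-b^3\big)+(a-b)\big(1-(b/a)^3\big)\Big].$$
The first term in the bracket exceeds $1/8$ when $b\ge2/5$, and the second does when $b\le2/5$. ∎

## Appendix B. Proof of Lemma 8.4

Along $\gamma$ we have $\ddot x=-x^{-2}+\mathcal F$, where $\mathcal F=m_3(r_{23}^{-2}-r_{13}^{-2})\ge0$ increases with $x$ and decreases with $\rho$. The function $x$ is bounded and initially increasing, and it has a first turning point. The lemma is invariant under scaling, so we may assume $x=2$ there.

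Since $\rho$ increases, from that time on $\ddot x<0$ whenever $x\le2$. Hence $x$ falls monotonically to the collision at $t_1$.

The Kepler energy $\dot x^2/2-1/x$ has derivative $\mathcal F\dot x$, so it is at most $-1/2$ on $(0,t_1)$. On each later rise, it is smaller than at the same height on the preceding fall, because $\mathcal F$ has decreased. It therefore never exceeds $-1/2$. Consequently
$$x\le2,\qquad x^2\dot x^2\le1,\qquad t_1\ge2\int_0^2\frac{dx}{\sqrt{2/x-1}}=2\pi .$$

Put $\mathsf s=M^{-1/3}\in(0,1)$, so that $\mu_2=1-\mathsf s^3$. For $t\ge t_1$, inequality (8) gives $x/\rho\le0.36\,\mathsf s$ and
$$\int_{t_1}^\infty\frac{m_3}{\rho^3}\,dt\le\frac{\mu_2}{9\pi},\qquad\int_{t_1}^\infty\frac{dt}{\rho^2}\le0.6\,\mathsf s^2 .$$

The convex function $((1-y)^{-3}-1)/(3y)$ equals $1$ at $0$ and is less than $2.62$ at $0.36$. So at $y=x/\rho$ it is at most $G=1+1.62\,\mathsf s$. It also dominates $((1-y)^{-2}-1)/(2y)$. Since $r_{23}\ge\rho-x$ and $r_{13}=r_{23}+x$, we obtain
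$$0\le\beta\le\frac{3Gm_3x^2}{\rho^3},\qquad\mathcal F\le\frac{2Gm_3x}{\rho^3}.$$

By (3), as long as $\ell\ne0$, the ratio $\chi=g/\ell$ satisfies $\chi(\infty)=0$ and
$$0\le\dot\chi=\alpha+\beta(\chi-\dot x)^2\le(\alpha+2\beta\dot x^2)+2\beta\chi^2 .$$
Here $\alpha=\mu_1/(\mu_2\rho^2)+\mathcal F$ and $\mu_1\le1/4$. Hence
$$I_1=\int_{t_1}^\infty(\alpha+2\beta\dot x^2)\,dt\le\frac{0.15\,\mathsf s^2}{\mu_2}+\frac{10\mu_2G}{9\pi},\qquad I_2=\int_{t_1}^\infty2\beta\,dt\le\frac{24\mu_2G}{9\pi},$$
and so
$$I_1I_2\le0.128\,\mathsf s^2G+0.301\,(\mu_2G)^2 .$$

The function $\mu_2G=(1-\mathsf s^3)(1+1.62\,\mathsf s)$ is concave.

- For $\mathsf s\le0.7$, its tangent at $1/2$ bounds it by $1.6$. Then $I_1I_2\le0.134+0.771<1$.
- For $\mathsf s\ge0.7$, it is decreasing and at most $1.41$. Then $I_1I_2\le0.336+0.599<1$.

Let $Z(t)=I_1+\int_t^\infty2\beta\chi^2$. Then $|\chi|\le Z$ and $-\dot Z\le2\beta Z^2$, so $1/Z\ge1/I_1-I_2>0$. Thus $\chi$ stays bounded down to $t_1$. Since $z$ never vanishes, neither does $\ell$. ∎
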